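\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\def\R{\mathbb R}
\def\S{\mathbb S}
\def\e{\varepsilon}
\def\h{\mathsf h}
\def\k{\mathsf k}
\def\cH{\mathcal H}
\def\cC{\mathcal C}

\begin{document}
\title[Optimal growth for the cubic Szeg\H{o} equation]{The optimal growth of Sobolev norms\\ for the cubic Szeg\H{o} equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how fast Sobolev norms can grow along the cubic Szeg\H{o} equation $i\partial_tu=\Pi(|u|^2u)$ on the circle. Let $s>\frac12$ and let $\omega\ge1$ be nondecreasing. Some $H^s$ solution satisfies $\|u(t)\|_{H^s}\ge e^{\omega(t)}$ for all large $t$ if and only if $\int^\infty\omega(t)^{2s+1}t^{-2}dt<\infty$, and the corresponding data are then dense. Every $H^s$ solution satisfies $\log\|u(t)\|_{H^s}=o(t^{1/(2s+1)})$, and generic solutions exceed any prescribed rate of this kind along a sequence of times. For smooth data, the optimal rate is $\exp(t^{o(1)})$. In particular, exponential growth never occurs, and there are smooth solutions whose $H^s$ norms tend to infinity for all $s>\frac12$. The proofs rely on the spectral analysis of a pair of Hankel operators.
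\end{abstract}
\maketitle

\section{Introduction}

On a compact domain, the conservation laws of a Hamiltonian partial differential equation usually control only a few derivatives of the solution. The higher Sobolev norms then measure the migration of energy toward small scales. Bourgain \cite{Bo} asked whether these norms can be unbounded, and at which rate they can grow. In this paper we answer the second question for the cubic Szeg\H{o} equation
\begin{equation}\label{szego}
i\partial_tu=\Pi(|u|^2u),
\end{equation}
where $\Pi$ is the orthogonal projector from $L^2(\S^1)$ onto the space $L^2_+$ of functions without negative frequencies. We set $H^s_+=H^s\cap L^2_+$, $C^\infty_+=C^\infty\cap L^2_+$, and $\|u\|_{H^s}^2=\sum_{k\ge0}(1+k)^{2s}|\hat u(k)|^2$.

Equation \eqref{szego} was introduced by G\'erard and Grellier \cite{GG1}. They showed that it defines a continuous global flow $Z(t)$ on $H^s_+$ for $s\ge\frac12$, that it has a Lax pair made of Hankel operators, and that $H^s$ norms grow at most exponentially if $s>1$. In the monograph \cite{GG}, they built a nonlinear Fourier transform for \eqref{szego}. They deduced that, for a dense $G_\delta$ set of data in $C^\infty_+$, the $H^s$ norms with $s>\frac12$ exceed every power of $t$ along one sequence of times, while the solution returns to its datum along another. The invariant tori carrying such solutions were studied further in \cite{GG3}.

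The exponential bound was expected to be optimal \cite[Remark 1]{GG}, and this is listed as an open problem in \cite{BE}. Exponential growth does occur for a perturbation of \eqref{szego} (Xu \cite{X}), for a quadratic analogue (Thirouin \cite{T}), for a truncation (Biasi and Evnin \cite{BE}), and for the half-wave equation when $\frac12<s<\frac32$ (Chen \cite{C}). On the line, Pocovnicu \cite{Po} found solutions of \eqref{szego} whose norms tend to infinity polynomially; see also \cite{GP}. On the circle, to our knowledge, the gap between superpolynomial and exponential growth has remained, and no solution was known whose norm tends to infinity.

Throughout, a \emph{rate} is a nondecreasing function $\omega:[0,\infty)\to[1,\infty)$. The relevant condition on a rate turns out to be
\begin{equation}\tag{$D_s$}
\int_1^\infty\omega(t)^{2s+1}\,\frac{dt}{t^2}<\infty .
\end{equation}
By monotonicity, it implies $\omega(t)=o(t^{1/(2s+1)})$.

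\begin{theorem}\label{main}
Let $s>\frac12$.
\begin{enumerate}
\item For every $u_0\in H^s_+$, there is a rate $\omega$ satisfying $(D_s)$ such that
$$\|Z(t)u_0\|_{H^s}\le e^{\omega(|t|)},\qquad t\in\R .$$
\item Conversely, let $\omega$ be a rate satisfying $(D_s)$. For a dense set of $u_0\in H^s_+$, and for every $\sigma\in(\frac12,s]$,
\begin{equation}\label{escape}
\lim_{|t|\to\infty}\frac{\log\|Z(t)u_0\|_{H^\sigma}}{\omega(|t|)}=+\infty .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{theorem}\label{smooth}
Call a rate \emph{subpolynomial} if it is $O(t^\e)$ for every $\e>0$.
\begin{enumerate}
\item For every $u_0\in C^\infty_+$ and $s>\frac12$, there is a subpolynomial rate $\omega$ such that $\|Z(t)u_0\|_{H^s}\le e^{\omega(|t|)}$.
\item For every subpolynomial rate $\omega$, a dense set of $u_0\in C^\infty_+$ satisfies \eqref{escape} for all $\sigma>\frac12$.
\end{enumerate}
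\end{theorem}

We infer the optimal form of the turbulence theorem of \cite{GG}, which corresponds to $X=C^\infty_+$ and $\omega(t)=\log(e+t)$ below.

\begin{corollary}\label{generic}
Let either $X=H^s_+$, with $s>\frac12$ and a rate $\omega(t)=o(t^{1/(2s+1)})$, or $X=C^\infty_+$, with a subpolynomial rate $\omega$. For all $u_0$ in a dense $G_\delta$ subset of $X$, there are sequences $\overline t_n,\underline t_n\to+\infty$ such that $Z(\underline t_n)u_0\to u_0$ in $X$ and
$$\frac{\log\|Z(\overline t_n)u_0\|_{H^\sigma}}{\omega(\overline t_n)}\longrightarrow+\infty$$
for every $\sigma>\frac12$ such that $X\subset H^\sigma$.
\end{corollary}

\begin{remark}
\leavevmode
\begin{itemize}
\item The exponential rate is thus never attained, and the expectation stated in \cite{GG} fails.
\item Since generic solutions are recurrent, the data satisfying \eqref{escape} form a meagre set. Hence ``dense'' cannot be replaced by ``generic'' in the two theorems.
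\item For data holomorphic near the closed unit disc, our proof gives the bound $\exp(C\log^2|t|)$ for large $|t|$. We do not claim that this last bound is optimal.
\end{itemize}
\end{remark}

Here is the origin of the exponent. For $H^s$ data, the $N$th singular value of the Hankel operator is at most of order $N^{-s}$, and its square is a frequency of the motion. Around it, consecutive frequencies are typically $N^{-2s-1}$ apart, so they need a time $N^{2s+1}$ to dephase. When $N$ consecutive angles of the nonlinear Fourier transform line up, the solution reaches the Fourier modes of order $e^{cN}$. That clustered singular values with aligned angles create singularities is the mechanism discovered in \cite{GG,GG3}. We show that it cannot act faster, and we construct data for which some group of angles is aligned at every large time, but which are as regular as their singular values permit.

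Section \ref{sec2} collects the facts on Hankel operators that we need. Section \ref{sec3} proves the upper bounds. Section \ref{sec4} constructs the growing solutions and completes the proofs, except for the regularity of the initial datum, which is established in Section \ref{sec5}. We write $a\simeq b$ if $a/b$ lies between two positive constants.

\section{Hankel operators and spectral data}\label{sec2}

Apart from Lemma \ref{lax}, whose short proof we include, this section recalls known results. Section numbers for \cite{GG} refer to arXiv:1508.06814.

\subsection{The operators $H_u$ and $K_u$}
Let $S$ be multiplication by $z=e^{ix}$ on $L^2_+$. For $u\in H^{1/2}_+$, the antilinear operators $H_uf=\Pi(u\bar f)$ and $K_u=S^*H_u=H_uS$ are Hilbert--Schmidt, and
$$(H_uf|g)=(H_ug|f),\qquad H_u1=u,\qquad K_u^2=H_u^2-(\cdot|u)u .$$
When the symbol is clear, we write $A=H_u^2$ and $B=K_u^2$. The closed range $\cH=(\ker H_u)^\perp$ of $H_u$ is invariant under $S^*$, $A$ and $B$. We measure high frequencies by $\theta_n(u):=\|S^{*n}H_u\|_{HS}$. For $\sigma\ge\frac12$,
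\begin{equation}\label{theta}
\theta_n(u)^2=\sum_{k\ge n}(k-n+1)|\hat u(k)|^2\le(1+n)^{1-2\sigma}\|u\|_{H^\sigma}^2 .
\end{equation}
We denote by $\varsigma_1(G)\ge\varsigma_2(G)\ge\dots$ the singular values of a compact operator $G$. By the Adamyan--Arov--Krein theorem \cite{AAK}, \cite[\S3.4]{GG}, for every $n\ge0$ there is a rational symbol $\phi$ such that $\operatorname{rank}H_\phi\le n$ and $\|H_u-H_\phi\|=\varsigma_{n+1}(H_u)$.

The next lemma is a form of the explicit formula of \cite{GG2}.

\begin{lemma}\label{lax}
Let $v\in H^s_+$, $s>\frac12$, $A=H_v^2$, $B=K_v^2$. Then $H_{Z(t)v}$ and $H_v$ have the same singular values, and
$$\theta_m(Z(t)v)=\|(e^{-itA}e^{itB}S^*)^mH_v\|_{HS},\qquad m\ge0 .$$
\end{lemma}
\begin{proof}
Let $u=Z(t)v$ and $T=\Pi|u|^2\Pi$. By \cite[\S2.2]{GG}, both $G=H_u$ and $G=K_u$ satisfy $\dot G=-i(TG+GT-G^3)$. Let $U$ be the unitary solution of $\dot U=-iTU$, $U(0)=I$. By antilinearity, $\tilde G=U^*GU$ solves $\partial_t\tilde G=i\tilde G^3$. Hence
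$$U^*H_uU=e^{itA}H_v,\qquad U^*K_uU=e^{itB}K_v .$$
As $K_u=S^*H_u$, we get $U^*S^*Ue^{itA}=e^{itB}S^*$ on $\cH$. By iteration,
$U^*S^{*m}H_uU=e^{itA}(e^{-itA}e^{itB}S^*)^mH_v$.
\end{proof}

\subsection{Simple symbols}\label{simple}
We only need the nonlinear Fourier transform of \cite{GG} when all its Blaschke products $\Psi_r$ are constant. It is convenient to use the complex coordinates $\h_j=s_{2j-1}\overline{\Psi}_{2j-1}$ and $\k_j=s_{2j}\Psi_{2j}$, where $s_1>s_2>\dots$ are the singular values of \cite{GG}.

Consider a finite or infinite square summable sequence of pairs $(\h_j,\k_j)$ such that $\lambda_j=|\h_j|^2$ and $\mu_j=|\k_j|^2$ satisfy $\lambda_1>\mu_1>\lambda_2>\mu_2>\dots>0$. By \cite[Theorem 2, \S3.2, \S3.5]{GG}, it is the \emph{spectral data} of a function $u\in H^{1/2}_+$ with the following properties. We call such functions \emph{simple symbols}.
\begin{enumerate}
\item[(a)] $\cH$ has an orthonormal basis $(e_j)$ with $H_ue_j=\h_je_j$ and $\tau_j:=(u|e_j)>0$. The closed range of $K_u$ has an orthonormal basis $(f_l)$ with $K_uf_l=\k_lf_l$ and $\kappa_l:=(u|f_l)>0$.
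\item[(b)] For $\zeta\notin[0,\lambda_1]$, the function $\Delta(\zeta):=\prod_j\frac{\lambda_j-\zeta}{\mu_j-\zeta}$ satisfies
$$\Delta(\zeta)=1+((B-\zeta)^{-1}u|u),\qquad \Delta(\zeta)^{-1}=1-((A-\zeta)^{-1}u|u).$$
\item[(c)] If the sequence is finite, the matrix $\mathscr L(z)=\big(\frac{\h_j-z\k_l}{\lambda_j-\mu_l}\big)_{j,l}$ is invertible for $|z|\le1$, and $u(z)={}^t\mathbf 1\,\mathscr L(z)^{-1}\mathbf 1$, where $\mathbf 1$ is the column of ones. If it is infinite, $u$ is the limit in $H^{1/2}_+$ of the symbols given by the truncated sequences.
\item[(d)] $Z(t)u$ is the simple symbol with data $(e^{it\lambda_j}\h_j,e^{it\mu_j}\k_j)$.
\end{enumerate}
Simple symbols with finite data are dense in $C^\infty_+$, and their orbits are quasiperiodic in $C^\infty_+$ \cite[\S6.2]{GG}.

Computing $((A-B)e_j|f_l)$, we find
\begin{equation}\label{cauchy}
(e_j|f_l)=\frac{\tau_j\kappa_l}{\lambda_j-\mu_l}.
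\end{equation}
Let $\cC$ be the antilinear isometry of $\cH$ fixing every $e_j$. It fixes $u$ and commutes with $A$, hence with $B$, so it fixes every $f_l$. Set $\h(\lambda_j)=\h_j$, $\k(\mu_l)=\k_l$ and $\k(0)=0$. Then, on $\cH$,
\begin{equation}\label{model}
H_u=\h(A)\,\cC,\qquad K_u=\k(B)\,\cC,\qquad S^*\h(A)=\k(B).
\end{equation}

\section{The upper bound}\label{sec3}

In this section we bound the growth of a solution by a function of its singular values. We first estimate the group $e^{itA}$ on $H^{1/4}_+$, where it is no longer unitary. Lemma \ref{lax} then yields a small gain of regularity over $H^{1/2}$, and an energy estimate does the rest.

Fix $s>\frac12$ and $u_0\in H^s_+\setminus\{0\}$. Constants may depend on $s$ and $u_0$. For $n\ge0$ and $\eta>0$, set
$$\delta_n=\sum_{k>n}\varsigma_k(H_{u_0})^2,\qquad b_n=\frac{\delta_n}{n+1},\qquad F(\eta)=\sum_{n\ge0}\log\Big(1+\frac{b_n}\eta\Big).$$
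For $t>0$, let $\eta(t)$ be the unique solution of $t\eta=F(\eta)$. We put $\Omega(t)=t\eta(t)=F(\eta(t))$ and $\Omega(0)=0$. This function is increasing. Since $1+b_0/\eta\le e^{F(\eta)}$, we have $b_0t\le e^{2\Omega(t)}$.

\begin{theorem}\label{upper}
We have $\|Z(t)u_0\|_{H^s}\le Ce^{C\Omega(|t|)}$ for all $t\in\R$.
\end{theorem}

\subsection{Proof of the first parts of Theorems \ref{main} and \ref{smooth}}
A polynomial of degree less than $n$ has a Hankel operator of rank at most $n$. Hence $\delta_n\le\sum_{k\ge n}(1+k)|\hat u_0(k)|^2$, and
$$\sum_n(n+1)^{2s-1}b_n\le C\|u_0\|_{H^s}^2 .$$
Let $\mathsf n(x)=\#\{n:b_n>x\}$, so that $F(\eta)=\int_0^\infty\frac{\mathsf n(x)}{x+\eta}dx$. Hilbert's inequality in $L^{2s}(0,\infty)$ gives
$$\int_0^\infty F^{2s}\le C\int_0^\infty\mathsf n^{2s}=C\sum_n\big((n+1)^{2s}-n^{2s}\big)b_n<\infty .$$
Since $\eta<\eta(t)$ if and only if $t<F(\eta)/\eta$, Fubini's theorem yields
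$$\int_0^\infty\Omega(t)^{2s+1}\frac{dt}{t^2}=\int_0^\infty t^{2s-1}\eta(t)^{2s+1}dt=\frac{2s+1}{2s}\int_0^\infty F^{2s}<\infty .$$
So $\omega=C(1+\Omega)$ satisfies $(D_s)$. If $u_0$ is smooth, this holds for every $s$, and $\omega$ is subpolynomial. \qed

\smallskip
For analytic data, $b_n$ decays exponentially, so $\Omega(t)\le\max(1,F(1/t))=O(\log^2t)$, as announced. We turn to the proof of Theorem \ref{upper}.

\subsection{The group $e^{itA}$ on $H^{1/4}_+$}
The operator $H_\phi$ acts on $H^{1/4}_+$, where the square of its Hilbert--Schmidt norm is
\begin{equation}\label{weighted}
\sum_{n,p\ge0}\Big(\frac{1+n}{1+p}\Big)^{1/2}|\hat\phi(n+p)|^2\le2\|H_\phi\|_{HS}^2 .
\end{equation}
The notation $\|\cdot\|_{HS}$ always refers to $L^2_+$.

\begin{lemma}\label{group}
Let $v$ belong to the orbit of $u_0$, and $A=H_v^2$. For $|t|\le T$, the norm of $e^{itA}$ on $H^{1/4}_+$ is at most $e^{98\Omega(T)}$.
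\end{lemma}
\begin{proof}
Let $G$ denote $H_v$ acting on $H^{1/4}_+$. Fix $n\ge0$, and choose $\phi$ with $\operatorname{rank}H_\phi\le2n$ and $\|H_{v-\phi}\|^2=\varsigma_{2n+1}(H_v)^2\le b_n$. Since $\varsigma_{k+2n}(H_{v-\phi})\le\varsigma_k(H_v)$, we have
$$\|H_{v-\phi}\|_{HS}^2\le3nb_n+\delta_n\le4\delta_n .$$
By \eqref{weighted}, $\sum_{k>2n}\varsigma_k(G)^2\le8\delta_n$. Hence the linear operator $X=G^2$ satisfies $\varsigma_{6n+1}(X)\le\varsigma_{3n+1}(G)^2\le8b_n$, and
$$\prod_k\Big(1+\frac{\varsigma_k(X)}\eta\Big)\le\prod_n\Big(1+\frac{8b_n}\eta\Big)^6\le e^{48F(\eta)} .$$
We use two classical inequalities for a trace class operator $Y$ with eigenvalues $y_k$ and with $I-Y$ invertible \cite[\S II.3 and Theorem V.5.1]{GK}:
$$\prod_k(1+|y_k|)\le\prod_k(1+\varsigma_k(Y)),\qquad\|(I-Y)^{-1}\|\prod_k|1-y_k|\le\prod_k(1+\varsigma_k(Y)).$$
The eigenvalues $x_k$ of $X$ are eigenvalues of $A$, so they lie in $[0,b_0]$. If $\zeta$ is at distance $\eta$ from this segment, then $|\zeta|\ge\eta$ and $|1-x_k/\zeta|^{-1}\le1+x_k/\eta$. Therefore $\|(\zeta-X)^{-1}\|\le\eta^{-1}e^{96F(\eta)}$. Cauchy's formula along the curve formed by these $\zeta$ gives
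$$\|e^{itX}\|\le(1+b_0/\eta)\,e^{T\eta+96F(\eta)}\le e^{T\eta+97F(\eta)} .$$
Take $\eta=\eta(T)$.
\end{proof}

\subsection{A gain of regularity}
Set $\gamma=\frac1{24}\min(s-\frac12,1)$.

\begin{lemma}\label{gain}
We have $\|Z(T)u_0\|_{H^{1/2+2\gamma}}\le Ce^{100\Omega(|T|)}$.
\end{lemma}
\begin{proof}
Let $v=Z(T)u_0$, $A=H_v^2$, $B=K_v^2$, $W=e^{iTA}e^{-iTB}$ and $\Omega=\Omega(|T|)$. By Lemma \ref{lax} with $t=-T$, we have $\|(WS^*)^mH_v\|_{HS}=\theta_m(u_0)$. Apply the identity
$$S^{*m}=(WS^*)^m+\sum_{i=1}^m(WS^*)^{m-i}(I-W)S^{*i}$$
to $S^{*k}H_v=H_vS^k$. This gives
$$\theta_{k+m}(v)\le\theta_m(u_0)+\sum_{l=k+1}^{k+m}\|(I-W)S^{*l}H_v\|_{HS}.$$
Now $I-W=W(W^*-I)$, and $W^*-I=-i\int_0^T(\cdot|e^{itA}v)\,e^{itB}v\,dt$. By the symmetry of the Hankel operator $S^{*l}H_v$, then by \eqref{weighted} and Lemma \ref{group},
$$\|(I-W)S^{*l}H_v\|_{HS}\le|T|\,\|v\|_{L^2}\sup_{|t|\le|T|}\|S^{*l}H_ve^{itA}v\|_{L^2}\le Cl^{-1/4}e^{100\Omega}.$$
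Here we used $\|v\|_{H^{1/2}}^2=b_0$ and $b_0|T|\le e^{2\Omega}$. Choose $m=\lceil k^{1/8}\rceil\le k$. By \eqref{theta},
$$\theta_{2k}(v)\le Cm^{1/2-s}+Cmk^{-1/4}e^{100\Omega}\le Ck^{-3\gamma}e^{100\Omega}.$$
Since $\sum_{j\ge4k}(1+j)|\hat v(j)|^2\le2\theta_{2k}(v)^2$, a dyadic summation concludes.
\end{proof}

\subsection{Proof of Theorem \ref{upper}}
Let $u=Z(t)u_0$ and $p(k)=(1+k)^{2s}$. The usual symmetrization gives
$$\Big|\frac d{dt}\|u\|_{H^s}^2\Big|\le\frac12\sum_{k_1+k_3=k_2+k_4}|p(k_1)-p(k_2)+p(k_3)-p(k_4)|\prod_{i=1}^4|\hat u(k_i)| .$$
All the frequencies are nonnegative, and by symmetry we may assume $k_1\ge k_2\ge k_4\ge k_3$. Then $k_1\le2k_2$ and $k_1-k_2\le k_4$, so the multiplier is at most
$$C(1+k_1)^{2s-1}(1+k_4)\le C(1+k_1)^s(1+k_2)^{s-\gamma}(1+k_4)^\gamma .$$
Young's inequality, interpolation and the conservation of the $L^2$ norm yield
$$\Big|\frac d{dt}\|u\|_{H^s}^2\Big|\le C\|u\|_{H^{1/2+2\gamma}}^2\|u\|_{H^s}\|u\|_{H^{s-\gamma}}\le Ce^{200\Omega(|t|)}\|u\|_{H^s}^{2-\gamma/s}.$$
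Hence $\|u\|_{H^s}^{\gamma/s}\le C+C|t|e^{200\Omega(|t|)}\le Ce^{202\Omega(|t|)}$. \qed

\section{Orbits escaping to infinity}\label{sec4}

We now define a simple symbol $w$ by its spectral data, and state three propositions from which the remaining assertions of the introduction follow. Two of them are proved in this section.

\subsection{A family of spectral data}\label{family}
Let $r=1.01$ and $t_n=r^n$ for $n\ge0$. Fix real numbers $N_n$ such that
\begin{equation}\label{N}
1\le\frac{N_{n+1}}{N_n}\le\sqrt r,\qquad N_n\ge(n+1)^2,\qquad\sum_n\frac{N_n^2}{t_n}<\infty .
\end{equation}
Set $a_n=\sum_{m\ge n}N_m/t_m$ and $I_n=(a_{n+1},a_n]$. Then
$$r^{-1}\le a_{n+1}/a_n\le r^{-1/2},\qquad101N_n\le a_nt_n\le CN_n .$$
For $x\in I_n$, put $\ell(x)=2\pi/t_n$ and $d(x)=\ell(x)/x$, so that $d(x)<1$ and $d(x)\simeq1/N_n$. Define
$$J(x)=\int_x^{a_0}\frac{dy}{\ell(y)},\qquad0<x\le a_0 .$$

Let $\beta\in(0,1]$ be a parameter. Cut each $I_n$ into four intervals of equal logarithmic length. Let $\alpha$ be the continuous function on $(0,a_0]$ such that $\alpha(a_n)=\frac14$ and such that $2\pi x\alpha'(x)$ equals $-\beta,\beta,\beta,-\beta$ on these four intervals, in this order. Then
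\begin{equation}\label{alpha}
\Big|\alpha-\frac14\Big|\le10^{-3},\qquad\int_{I_n}\Big(\alpha(x)-\frac14\Big)\frac{dx}x=0,
\end{equation}
and $J-\alpha$ is strictly decreasing. For $j\ge1$, define $\lambda_j$ and $\mu_j$ by
\begin{equation}\label{lambdamu}
J(\lambda_j)=j,\qquad J(\mu_j)=j+\alpha(\mu_j).
\end{equation}
These numbers interlace, $O(N_n)$ of them lie in $I_n$, and $\sum\lambda_j\le C\sum a_nN_n<\infty$. We denote by $w$ the simple symbol with data
$$\h_j=\lambda_j^{1/2},\qquad\k_j=\mu_j^{1/2+i\beta}.$$

\begin{proposition}\label{regular}
If $\beta$ is small enough, then $w\in H^s_+$ for every $s>\frac12$ such that $\sum_nN_n^{2s+1}/t_n<\infty$.
\end{proposition}

Let $v$ be a simple symbol with finite data, and let $w'$ be a simple symbol whose singular values are all smaller than those of $v$. We denote by $v\,\sharp\,w'$ the simple symbol whose data are those of $v$ followed by those of $w'$.

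\begin{proposition}\label{growth}
Let $u=v\,\sharp\,w$ and $\sigma>\frac12$. There is $c>0$ such that, for $n$ large and $t_n\le|t|\le t_{n+1}$,
$$\log\|Z(t)u\|_{H^\sigma}\ge cN_n .$$
\end{proposition}

\begin{proposition}\label{glue}
Let $v$ be a simple symbol with finite data, and $s>\frac12$. For every simple symbol $w'$ with $\|w'\|_{H^s}$ small enough, we have $\|v\,\sharp\,w'-v\|_{H^s}\le C\|w'\|_{H^s}$. If moreover $w'\in C^\infty_+$, then $v\,\sharp\,w'\in C^\infty_+$.
\end{proposition}

\subsection{Proof of the second parts of Theorems \ref{main} and \ref{smooth}, and of Corollary \ref{generic}}
Let $\omega$ satisfy $(D_s)$, or be subpolynomial. Choose a rate $\omega_1$ with the same property such that $\omega_1/\omega\to\infty$ and $\omega_1(t_n)\ge(n+1)^2$. Set
$$N_n=\sup_{m\ge n}r^{-(m-n)/2}\omega_1(t_m).$$
Then
$$\sum_n\frac{N_n^{2s+1}}{t_n}\le\sum_m\frac{\omega_1(t_m)^{2s+1}}{t_m}\sum_{n\le m}r^{-(m-n)(s-1/2)}<\infty,$$
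for the given $s$, or for every $s>\frac12$ in the subpolynomial case. Conditions \eqref{N} hold. By Proposition \ref{regular}, for a suitable $\beta$, the function $w$ belongs to $H^s_+$, respectively to $C^\infty_+$.

Let $v$ be any simple symbol with finite data. For small $\e>0$, set
$$u^\e=v\,\sharp\,(\e w)=\e\big((\e^{-1}v)\,\sharp\,w\big).$$
By Proposition \ref{glue}, $u^\e\to v$ in $H^s_+$, respectively in $C^\infty_+$, as $\e\to0$. Fix $\e$, and choose $n_1$ with $r^{n_1}\ge r\e^{-2}$. We use the scaling $Z(t)(\e u)=\e Z(\e^2t)u$ and Proposition \ref{growth}. For $t_n\le\e^2|t|\le t_{n+1}$ and $n$ large, they give
$$\log\|Z(t)u^\e\|_{H^\sigma}\ge cN_n\ge c'N_{n+n_1}\ge c'\omega_1(|t|).$$
So $u^\e$ satisfies \eqref{escape}. Since the symbols $v$ are dense, the two theorems are proved.

For the corollary, we follow the Baire argument of \cite[\S6.1]{GG}. For a large integer $M$, consider the two subsets of $X$ defined respectively by
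$$\exists\,t>M:\ \|Z(t)u_0\|_{H^{1/2+1/M}}>e^{M\omega(t)},\qquad\exists\,t>M:\ \operatorname{dist}_X(Z(t)u_0,u_0)<\frac1M .$$
Both are open. The second is dense, because it contains the quasiperiodic data. If $X=C^\infty_+$, the first is dense by Theorem \ref{smooth}. If $X=H^s_+$, choose $y_i\uparrow\infty$ with $\sum_i\omega(y_i)^{2s+1}/y_i<\infty$. The rate equal to $\omega(y_i)$ on $[y_i,y_{i+1})$, and to $1$ before $y_1$, satisfies $(D_s)$. So the first set is dense by Theorem \ref{main}. It remains to intersect all these sets. \qed

\subsection{Aligned angles: proof of Proposition \ref{growth}}
We construct an almost eigenvector of $S^*$ in the range of $H_{Z(t)u}$, with an eigenvalue of modulus one and an exponentially small error.

Let $\pm$ be the sign of $t$, so that $|t\mp t_n|\le t_n/100$. Let $[x_*-R,x_*+R]$ be one of the four parts of $\overline{I_n}$ on which $2\pi x\alpha'(x)=\pm\beta$. We have $R\simeq a_n$ and $R\le x_*/4$. On this interval, the functions $t_nx+2\pi J(x)$ and $\beta\log x\mp2\pi\alpha(x)$ are constant. By \eqref{lambdamu}, the numbers $e^{\pm it_n\lambda_j}$ for $\lambda_j$ in this interval are therefore all equal. So are the numbers $e^{\pm it_n\mu_j}\mu_j^{i\beta}$ for $\mu_j$ in this interval.

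Let now $A,B,\h,\k$ be the objects of \eqref{model} for the symbol $Z(t)u$. By property (d), there are unimodular constants $c_1,c_2$ such that, at the eigenvalues lying in $[x_*-R,x_*+R]$,
$$\h=c_1G,\qquad\k=c_2G,\qquad\text{where }G(x)=\sqrt x\,e^{i(t\mp t_n)x}.$$
The function $G$ is holomorphic near the disc $|x-x_*|\le2R$, and bounded there by $Ce^{Rt_n/50}$. Set $m=\lfloor Rt_n/2\pi\rfloor-1$, and let $P$ be the Taylor polynomial of $G$ of degree $m-1$ at $x_*$. We claim that, on the whole spectrum of $A$, respectively of $B$, in $\cH$,
\begin{equation}\label{taylor}
|\h(x)-c_1P(x)|,\ |\k(x)-c_2P(x)|\ \le\ Ce^{Rt_n/50}\Big(\frac{|x-x_*|}R\Big)^m .
\end{equation}
For $|x-x_*|\le R$, this is the Cauchy estimate of the remainder. For $|x-x_*|\ge R$, the Cauchy estimates show that $|P|$ itself obeys this bound, while $\h$ and $\k$ are bounded.

At least $m+1$ eigenvalues of $A$ lie within $R/2$ of $x_*$. The span of their eigenvectors contains a unit vector $f$ orthogonal to $A^iZ(t)u$ for $0\le i<m$. Since $B=A-(\cdot|Z(t)u)Z(t)u$, an induction gives $B^if=A^if$ for $i\le m$. In particular,
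$$P(B)f=P(A)f,\qquad\|(B-x_*)^mf\|=\|(A-x_*)^mf\|\le(R/2)^m .$$
Set $g=\h(A)f=H_{Z(t)u}\cC f$. By \eqref{model} and \eqref{taylor},
$$\Big\|S^*g-\frac{c_2}{c_1}g\Big\|\le Ce^{Rt_n/50}2^{-m}\le C'e^{-c'N_n}=:\e_n,$$
because $\frac{\log2}{2\pi}>\frac1{50}$ and $Rt_n\simeq N_n$. Moreover $\|g\|\ge\sqrt{a_{n+1}}$. Take $L=\lfloor\sqrt{a_{n+1}}/(2\e_n)\rfloor$. Then, by \eqref{theta},
$$\tfrac12\sqrt{a_{n+1}}\le\|g\|-L\e_n\le\|S^{*L}g\|\le\theta_L(Z(t)u)\le(1+L)^{1/2-\sigma}\|Z(t)u\|_{H^\sigma}.$$
As $|\log a_{n+1}|=O(n)=o(N_n)$, the proposition follows. \qed

\subsection{Concatenation: proof of Proposition \ref{glue}}
In this proof, $A,B,K,e_j,f_l,\lambda_j,\dots$ refer to $w'$, and the data of $v$ carry a superscript $v$. Assume first that $w'$ has finite data. The matrix of $v\,\sharp\,w'$ in property (c) is
$$\begin{pmatrix}\mathscr L^v&\mathscr A\\ \mathscr B&\mathscr L\end{pmatrix},\qquad\mathscr A_{al}=\frac{\h^v_a-z\k_l}{\lambda^v_a-\mu_l},\qquad\mathscr B_{jb}=\frac{\h_j-z\k^v_b}{\lambda_j-\mu^v_b}.$$
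Block inversion gives
\begin{equation}\label{schur}
v\,\sharp\,w'=w'+({}^t\mathbf 1-{}^t\mathbf 1\mathscr L^{-1}\mathscr B)\,(\mathscr L^v-\mathscr A\mathscr L^{-1}\mathscr B)^{-1}(\mathbf 1-\mathscr A\mathscr L^{-1}\mathbf 1).
\end{equation}
We express the three terms containing $\mathscr L^{-1}$ by means of $w'$. By \eqref{cauchy},
$$\sum_l\frac{\kappa_lf_l}{\lambda_j-\mu_l}=\frac{e_j}{\tau_j},\qquad\sum_l\frac{\k_l\kappa_lf_l}{\lambda_j-\mu_l}=\frac{Ke_j}{\tau_j}=\frac{\h_jS^*e_j}{\tau_j}.$$
For $g\in H^s_+$, the map $f\mapsto\Pi(\bar gf)$ commutes with $S^*$. Hence the column $\mathcal U_g=(\kappa_l\Pi(\bar gf_l))_l$ satisfies
$$(\mathscr L\,\mathcal U_g)_j=\frac{\h_j}{\tau_j}(I-SS^*)\Pi(\bar ge_j)=\frac{\h_j}{\tau_j}(e_j|g).$$
Let $\phi$ be a real function. The right-hand side equals $\h_j\phi(\lambda_j)$ if $g=\phi(A)w'$. It equals $\phi(\lambda_j)$ if $g=\phi(A)1$, since $\h_j(e_j|1)=(w'|e_j)=\tau_j$. This computes $\mathscr L^{-1}\mathbf 1$ and $\mathscr L^{-1}\mathscr B$.

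Consequently, each entry of ${}^t\mathbf 1\mathscr L^{-1}\mathscr B$, $\mathscr A\mathscr L^{-1}\mathbf 1$ and $\mathscr A\mathscr L^{-1}\mathscr B$ is a combination of functions $\Pi(\bar gf)$ with
\begin{gather*}
f\in\{w',\ (\lambda^v_a-B)^{-1}w',\ K(\lambda^v_a-B)^{-1}w'\},\\
g\in\{1,\ (A-\mu^v_b)^{-1}1,\ (A-\mu^v_b)^{-1}w'\}.
\end{gather*}
The coefficients are polynomials in $z$ which depend only on $v$. If $w'$ has infinite data, we define the three terms by the same expressions.

Since $H^s$ is an algebra, the norms of $H_{w'}$ and $K$ on $H^s_+$ are $O(\|w'\|_{H^s})$. So, for $\|w'\|_{H^s}$ small, all these entries are $O(\|w'\|_{H^s})$ in $H^s_+$. As $(\mathscr L^v)^{-1}$ is holomorphic near the closed disc, the middle matrix in \eqref{schur} is invertible over the algebra $H^s_+$, by a Neumann series. The right-hand side of \eqref{schur} is thus $v+O(\|w'\|_{H^s})$ in $H^s_+$.

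Formula \eqref{schur} remains true for infinite data. Indeed, the truncations of $w'$ converge in $H^{1/2}_+$, so the corresponding functions $f,g$ converge in $L^2_+$. Hence all the entries converge pointwise in the open disc, and so does the left-hand side by (c).

Finally, if $w'$ is smooth, then $H_{w'}$ and $K$ map $L^2_+$ into $C^\infty_+$. All the functions $f,g$ above are then smooth, and so is \eqref{schur}. \qed

\section{Regularity of the datum}\label{sec5}

It remains to prove Proposition \ref{regular}. All the operators now refer to $w$ and act on $\cH$; by \eqref{model}, $H_w=A^{1/2}\cC$ and $K_w=B^{1/2+i\beta}\cC$. We shall see that the shift dissipates the quadratic form of $A^{1/2}$, and that the factor $B^{i\beta}$ forces the first $m$ modes to lose their energy within $O(m)$ steps. Constants depend on $(N_n)$. Until $\beta$ is fixed, they are independent of $\beta$ unless this is indicated.

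\subsection{The function $\Delta$ and the norming constants}

\begin{lemma}\label{Delta}
We have $|\Delta(x+i\ell(x))|\simeq x^{-1/4}$ for $0<x\le a_0$, and $\Delta(-y)\simeq1+y^{-1/4}$ for $y>0$.
\end{lemma}
\begin{proof}
For $y\ge a_0$, we have $1\le\Delta(-y)\le\Delta(-a_0)$. So let $\zeta=x+i\ell(x)$ or $\zeta=-x$, with $0<x\le a_0$. Denote by $\xi$ the indicator function of $\bigcup_j[\mu_j,\lambda_j]$. Then
$$\log|\Delta(\zeta)|=\operatorname{Re}\int_0^{a_0}\frac{\xi(y)}{y-\zeta}\,dy,\qquad\xi=\tfrac14+(\alpha-\tfrac14)+(\xi-\alpha).$$
Since $|a_0-\zeta|\simeq1$ and $|\zeta|\simeq x$, the first term contributes $-\frac14\log x+O(1)$.

Extend the second term by zero beyond $a_0$; it remains continuous. The region $y\le x/2$ contributes $O(1)$. For $y\ge2x$, we write $(y-\zeta)^{-1}=y^{-1}+O(xy^{-2})$ and use \eqref{alpha}. On $[x/2,2x]$, the function is $O(1/x)$-Lipschitz, and $\operatorname{Re}\int_{x/2}^{2x}(y-\zeta)^{-1}dy=O(1)$. So the second term contributes $O(1)$.

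For the third term, let $\Xi(y)=\int_0^y(\xi-\alpha)$. If $[\lambda_{j+1},\lambda_j]\subset I_n$, this cell has length $\ell=2\pi/t_n$, and $\lambda_j-\mu_j=\ell\alpha(\mu_j)$. The integral of $\xi-\alpha$ over the cell is therefore $O(\ell^2/a_n)$. There are $O(a_n/\ell)$ such cells, so the integral over any subinterval of $I_n$ is $O(1/t_n)$. Summing over $n$ gives $\Xi=O(\ell)$. After an integration by parts, the third term contributes at most
$$C+C\int_0^{a_0}\frac{\ell(y)}{|y-\zeta|^2}\,dy\le C+C\ell(x)\int_0^{2x}\frac{dy}{|y-\zeta|^2}+C\sum_n\frac1{N_n}=O(1).\qedhere$$
\end{proof}

By (b), the second estimate shows that $w\perp\ker B$. So $\ker B\subset\ker A$ in $L^2_+$, and $(f_l)$ is a basis of $\cH$. Taking imaginary parts in (b) at the points $\mu_l+i\ell(\mu_l)$ and $\lambda_j+i\ell(\lambda_j)$, we also obtain
\begin{equation}\label{norming}
\kappa_l^2\le C\ell(\mu_l)\,\mu_l^{-1/4},\qquad\tau_j^2\le C\ell(\lambda_j)\,\lambda_j^{1/4}.
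\end{equation}

\subsection{A stationary estimate}
Set $p=\frac12+i\beta$, and, for $x\in\cH$,
$$E(x)=\|A^{1/4}x\|^2,\qquad D(x)=E(x)-\|B^{1/4}x\|^2 .$$
For $y>0$, the operator $R_y=(B+y)^{-1}-(A+y)^{-1}$ is nonnegative, and
$$(R_yx|x)=\frac{|(x|(B+y)^{-1}w)|^2}{\Delta(-y)}=\Delta(-y)\,|(x|(A+y)^{-1}w)|^2 .$$
For $0<\operatorname{Re}q<1$, we have $A^q-B^q=\frac{\sin\pi q}\pi\int_0^\infty y^qR_y\,dy$. Hence
$$D(x)=\frac1\pi\int_0^\infty\sqrt y\,(R_yx|x)\,dy\ge0,$$
and, by the Cauchy--Schwarz inequality,
\begin{equation}\label{form}
|((A^q-B^q)x|x')|\le C\sqrt{D(x)D(x')},\qquad q\in\{\tfrac12,p\}.
\end{equation}
In what follows, $\nu$ runs over all the $\lambda_j$ and all the $\mu_l$, and $\varphi_\nu$ is the corresponding vector $e_j$ or $f_l$. Inserting \eqref{norming} and Lemma \ref{Delta} into the formula for $D$, we get
$$D(f_l)\le C\kappa_l^2\int_0^\infty\frac{y^{3/4}\,dy}{(\mu_l+y)^2},\qquad D(e_j)\le C\tau_j^2\int_0^\infty\frac{y^{1/2}+y^{1/4}}{(\lambda_j+y)^2}\,dy,$$
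and so, in both cases,
\begin{equation}\label{diag}
D(\varphi_\nu)\le C\,d(\nu)\sqrt\nu .
\end{equation}

\begin{lemma}\label{static}
If $\beta$ is small enough, the following holds for all $m\ge1$, $|z|=1$ and $x\in\cH$. With $g=(A^{1/2}-zB^p)x$,
$$E(x)\le C_\beta\,mD(x)+C_\beta\,m^2\big(\|A^{-1/4}g\|^2+\|B^{-1/4}g\|^2\big)+2\sqrt{\lambda_m}\,\|x\|^2 .$$
\end{lemma}
\begin{proof}
Set $X_\nu=\nu^{1/4}|(x|\varphi_\nu)|$ and $Y_\nu=\nu^{-1/4}|(g|\varphi_\nu)|$. We use the two decompositions
$$A^{1/2}-zB^p=(A^{1/2}-zA^p)+z(A^p-B^p)=(B^{1/2}-zB^p)+(A^{1/2}-B^{1/2}).$$
Test the first against $e_j$ and the second against $f_l$. By \eqref{form} and \eqref{diag},
\begin{equation}\label{component}
|1-z\nu^{i\beta}|\,X_\nu\le Y_\nu+C\sqrt{d(\nu)D(x)} .
\end{equation}
The values of $J$ at two distinct points $\nu,\nu'$ differ by at least $\frac15$. So there is $c_0\in(0,1]$ such that $|\log\nu-\log\nu'|\ge c_0(d(\nu)+d(\nu'))$. Let $\mathcal Z=\{y\in\R:ze^{i\beta y}=1\}$, an arithmetic progression of step $2\pi/\beta$. We call $\nu$ \emph{resonant} if $\operatorname{dist}(\log\nu,\mathcal Z)<c_0d(\nu)$. Two distinct resonant points are close to distinct points of $\mathcal Z$, so their logarithms are more than $4/\beta$ apart.

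\smallskip\noindent\emph{Nonresonant points.}
We have $|1-z\nu^{i\beta}|\ge\frac{2\beta}\pi\operatorname{dist}(\log\nu,\mathcal Z)$. For the nonresonant $\nu\in I_n$, the points $\log\nu$ are at distance at least $c/N_n$ from each other and from $\mathcal Z$. Therefore
$$\frac1{|1-z\nu^{i\beta}|}\le C_\beta N_n,\qquad\sum_{\nu\in I_n\text{ nonresonant}}\frac{d(\nu)}{|1-z\nu^{i\beta}|^2}\le C_\beta N_n .$$
By \eqref{N} and $J(\lambda_m)=m$, the sum of the $N_n$ over the $I_n$ which meet $[e^{-1/\beta}\lambda_m,a_0]$ is at most $C_\beta m$. So \eqref{component} gives
\begin{equation}\label{nonres}
\Sigma:=\sum_{\nu\ge e^{-1/\beta}\lambda_m,\ \nu\text{ nonresonant}}X_\nu^2\ \le\ C_\beta\,mD(x)+C_\beta\,m^2\sum_\nu Y_\nu^2 .
\end{equation}

\noindent\emph{Resonant points.}
Let $\lambda_j$ be resonant, with $j\le m$. We expand $(x|e_j)=\sum_l(x|f_l)(f_l|e_j)$, and call $l$ \emph{near} $j$ if $|\log(\lambda_j/\mu_l)|\le1/\beta$. Such a $\mu_l$ is nonresonant, it occurs in $\Sigma$, and $l$ is near no other resonant index. By the Cauchy--Schwarz inequality,
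$$X_{\lambda_j}\le\Big(e^{1/(2\beta)}\sum_{l\text{ near }j}X_{\mu_l}^2\Big)^{1/2}+\sum_l\Gamma_{jl}X_{\mu_l},$$
where $\Gamma_{jl}=0$ if $l$ is near $j$, and otherwise, by \eqref{cauchy} and \eqref{norming},
$$\Gamma_{jl}:=\Big(\frac{\lambda_j}{\mu_l}\Big)^{1/4}|(e_j|f_l)|\le C\sqrt{d(\lambda_j)d(\mu_l)}\;e^{-|\log(\lambda_j/\mu_l)|/8}.$$
The sum of $d(\nu)$ over an interval of logarithmic length one is bounded. Schur's test with the weights $\sqrt d$ thus gives $\|\Gamma\|_{\ell^2\to\ell^2}\le Ce^{-1/(8\beta)}$, with $C$ independent of $\beta$. We choose $\beta$ so small that this bound is at most $\frac12$.

Now $\sum_lX_{\mu_l}^2=\|B^{1/4}x\|^2\le E(x)$. Splitting $E(x)=\sum_jX_{\lambda_j}^2$ into the indices $j>m$, the nonresonant $j\le m$ and the resonant $j\le m$, we obtain
$$E(x)\le\sqrt{\lambda_m}\,\|x\|^2+\Sigma+2e^{1/(2\beta)}\Sigma+\tfrac12E(x).$$
Together with \eqref{nonres}, this proves the lemma.
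\end{proof}

\subsection{Proof of Proposition \ref{regular}}
We fix $\beta$ as in Lemma \ref{static}. Let $P_\cH$ be the orthogonal projector of $L^2_+$ onto $\cH$, and consider the contraction $V=\cC P_\cH S\cC$ of $\cH$. The identity $K_w=H_wS$ reads
$$A^{1/2}V=B^p .$$
Therefore
$$E(Vx)=(B^px|Vx)\le\|B^{1/4}x\|\,\|B^{1/4}Vx\|\le\|B^{1/4}x\|\,E(Vx)^{1/2},$$
which gives the dissipation inequality
\begin{equation}\label{dissip}
E(Vx)\le E(x)-D(x).
\end{equation}
Set $\mathcal E_L=\|A^{1/4}V^L\|^2$. Since $\ker H_w$ is invariant under $S$, we have $P_\cH S^L=\cC V^L\cC P_\cH$. Using $(S^{*2L}H_wf|g)=(H_wP_\cH S^Lf|P_\cH S^Lg)$ and $H_w=A^{1/4}\cC A^{1/4}$, we infer
\begin{equation}\label{tail}
\|S^{*2L}w\|_{L^2}\le\|S^{*2L}H_w\|\le\mathcal E_L .
\end{equation}

To estimate $\mathcal E_L$, we use the time cutoff which turns a resolvent estimate into an observability inequality in control theory \cite{BZ}. Let $L\ge2$, $x_0\in\cH$, $x_n=V^nx_0$, and $\chi_n=\min(n,L-n)/L$ for $0\le n\le L$. The vector $x(z)=\sum_n\chi_nz^nx_n$ satisfies
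$$g(z):=(A^{1/2}-zB^p)x(z)=\sum_{n=1}^L(\chi_n-\chi_{n-1})z^nA^{1/2}x_n,\qquad A^{1/2}x_n=B^px_{n-1}.$$
Apply Lemma \ref{static} to $x(z)$, and average over $|z|=1$ using Plancherel's formula. By \eqref{dissip}:
\begin{itemize}
\item the mean of $E(x(z))$ is at least $E(x_L)\sum\chi_n^2$;
\item the mean of $D(x(z))$ is at most $\sum_nD(x_n)\le E(x_0)$;
\item the mean of $\|A^{-1/4}g(z)\|^2+\|B^{-1/4}g(z)\|^2$ is at most $2E(x_0)/L$.
\end{itemize}
Moreover, the mean of $\|x(z)\|^2$ is at most $\|x_0\|^2\sum\chi_n^2$, and $\sum\chi_n^2\simeq L$. Hence, for $1\le m\le L$,
$$E(V^Lx_0)\le C\frac mL\,E(x_0)+2\sqrt{\lambda_m}\,\|x_0\|^2 .$$
Replacing $x_0$ by $V^Lx_0$, we obtain
$$\mathcal E_{2L}\le C\frac mL\,\mathcal E_L+2\sqrt{\lambda_m}.$$
Given $s$, fix $i_0\ge1$ such that $C2^{-i_0}\le2^{-s-1}$, and take $L=2^i$, $m=2^{i-i_0}$. The numbers $\pi_i=2^{is}\mathcal E_{2^i}$ satisfy
$$\pi_{i+1}\le\tfrac12\pi_i+2^{(i+1)s+1}\sqrt{\lambda_{2^{i-i_0}}},\qquad i\ge i_0 .$$
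By \eqref{tail}, it follows that
$$\|w\|_{H^s}^2\le C+C\sum_i\pi_i^2\le C+C\sum_jj^{2s-1}\lambda_j .$$

Finally, let $M_n=N_0+\dots+N_n$. If $\lambda_j\in I_n$, then $j\le M_n$ and $\lambda_j\le CM_n/t_n$. So the last sum is at most $C\sum_nM_n^{2s+1}/t_n$. With $\vartheta=1/(2s+1)$, we have
$$M_nt_n^{-\vartheta}=\sum_{m\le n}r^{-(n-m)\vartheta}N_mt_m^{-\vartheta}.$$
Young's inequality in $\ell^{2s+1}$ then gives $\sum_nM_n^{2s+1}/t_n\le C\sum_nN_n^{2s+1}/t_n<\infty$. This proves Proposition \ref{regular}, and completes the proofs of Theorems \ref{main} and \ref{smooth}. \qed

\end{document}
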